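# Singular strata of Brakke flows: rectifiability, and the failure of the Naber–Valtorta bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that White's singular strata of an arbitrary integral Brakke flow are parabolically rectifiable, and that the spine of the tangent flows is unique almost everywhere. We replace the power loss in the Cheeger–Haslhofer–Naber volume estimate by a power of a logarithm. We then show that a logarithm is necessary: the quantitative strata can have infinite measure. The positive results also hold for the harmonic map flow and the Yang–Mills flow.

## 1. Introduction

Write points of $\mathbb R^N\times\mathbb R$ as $X=(x,t_X)$, and let
$$d(X,Y)=\|X-Y\|=\max\{|x-y|,|t_X-t_Y|^{1/2}\}.$$
For this metric, $P_r(X)$ is the open ball, $P_r=P_r(0)$, $T_r$ is the $r$-neighbourhood, and $\mathcal P^k$ is Hausdorff measure.

A tangent flow of an $m$-dimensional Brakke flow is self-similar for $t<0$. Its *spine* $V$ is the space of spatial translations preserving its part in $\{t<0\}$. Put $D=\dim V+2$ if the tangent flow is static for all $t\in\mathbb R$, and $D=\dim V$ otherwise. White's stratum $S^k$ is the set of points at which every tangent flow has $D\le k$.

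For stationary harmonic maps and varifolds, Naber and Valtorta [NV1, NV2] proved that the $k$-th stratum is rectifiable, and that its quantitative version has bounded $k$-dimensional Minkowski content. We settle both questions for flows. The first statement remains true and the second is false.

### Previous results

* For general Brakke flows, White [W1] proved $\dim S^k\le k$. Cheeger, Haslhofer and Naber [CHN1] introduced quantitative strata $\mathcal S^k_{\eta,r}$ and proved
$$\operatorname{Vol}(T_r(\mathcal S^k_{\eta,r})\cap P_1)\le C_\kappa r^{N+2-k-\kappa}\quad\text{for all }\kappa>0.$$
They treated the harmonic map flow in [CHN2].
* Rectifiability or sharp measure bounds are known in special cases: cylindrical singularities (Colding–Minicozzi [CM]), mean-convex flows (Fang–Li [FL]), and embedded surfaces in $\mathbb R^3$ (Huang–Jiang [HJ]).
* Fu, Wang, Wu and Zhang [FWWZ] proved rectifiability of the spatial strata in each *fixed time slice* of a harmonic map flow. Liu and Workman [LW] proved that the whole support of a Brakke flow is parabolically $(m+2)$-rectifiable.
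* Koirala [K] has announced a parabolic Reifenberg theorem for measures, deferring applications to geometric flows. We do not use it.

### Setting

Fix $0<q\le N$ and put $m=N-q$. A **stress–energy flow** on an open subset of $\mathbb R^N\times\mathbb R$ is a Radon measure $\mu$ together with a positive semidefinite $(N+1)\times(N+1)$ matrix of Radon measures $Q=\begin{pmatrix}A&b\\ b^T&c\end{pmatrix}$ such that, as distributions,
$$\operatorname{tr}A=q\mu,\qquad \operatorname{div}A=\nabla\mu+b,\qquad \partial_t\mu=\operatorname{div}b-c. \tag{1}$$
The inequality $\partial_t\mu\le\operatorname{div}b-c$ is enough, since its defect can be added to $c$. The definition is close to the generalized flows of Ambrosio and Soner [AS]. Writing $Q[Z]=Z^TQZ$, we have the following examples.

* *Integral Brakke flows.* Here $\mu=\mu_t\,dt$, $q$ is the codimension, and $Q[(v,a)]=|v^\perp-aH|^2\mu$. Equations (1) come from the first variation formula, Brakke's inequality, and the perpendicularity of $H$ [B].
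* *Weak harmonic map flows* satisfying the stationarity identity and the local energy inequality. Here $q=2$, $\mu=\frac12|\nabla u|^2$, and $Q[(v,a)]=|\partial_vu+a\partial_tu|^2$.
* *Smooth Yang–Mills flows* $\nabla_t$. Here $q=4$, $\mu=\frac12|F|^2$, and $Q[(v,a)]=|\iota_vF+a\,\partial_t\nabla_t|^2$.
* *Weak-$*$ limits* of these, including their defect measures, because (1) is linear.

The rescaling of $\mu$ at $X$ and scale $r$ is $E\mapsto r^{-m-2}\mu(\{X+(rz,r^2t):(z,t)\in E\})$. For $A,b,c$ the factors are $r^{-m-2},r^{-m-1},r^{-m}$. Tangent flows, spines, $D$ and $S^k$ are defined from $\mu$ as above. We always take $0\le k\le N$, which includes all of White's strata $S^0,\dots,S^{m+1}$ of a Brakke flow.

A homogeneous $k$-plane is either $V\times\{0\}$ with $\dim V=k$, or $V\times\mathbb R$ with $\dim V=k-2$. Let $\Pi$ be the orthogonal projection onto it. A set is an *$L$-graph* over this plane if $\|(I-\Pi)(X-Y)\|\le L\|\Pi(X-Y)\|$ for all its points $X,Y$. Following Mattila [M], a set is *parabolically $k$-rectifiable* if, for every $L>0$, countably many such $L$-graphs cover $\mathcal P^k$-almost all of it.

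### New results

**Theorem A.** *For every stress–energy flow, $S^k$ is parabolically $k$-rectifiable. At $\mathcal P^k$-almost every point of $S^k$, all tangent flows have $D=k$ and have the same spine.*

The quantitative strata $S^k_{\varepsilon,r}\subset\overline P_1$ and $S^k_\varepsilon=S^k_{\varepsilon,0}$ are defined in §2. For Brakke flows they contain those of [CHN1] (Lemma 3).

**Theorem B.** *If the flow is defined on $P_5$ and $\mu(P_5)\le\Lambda$, then*
$$\operatorname{Vol}\big(T_r(S^k_{\varepsilon,r})\big)\le C\,r^{N+2-k}\log^p(2/r)\qquad(0<r\le1),$$
*where $C$ and $p$ depend only on $N,q,\Lambda,\varepsilon$.*

**Theorem C.** *For every $k\ge0$ there are $\varepsilon,c_0>0$ and an eternal integral Brakke flow of hypersurfaces in $\mathbb R^N$, $N=k+3$, with entropy at most $5$, such that $\mathcal P^k(S^k_\varepsilon)=\infty$ and*
$$\operatorname{Vol}\big(T_r(S^k_\varepsilon)\big)\ge c_0\,r^{N+2-k}\log(2/r)\qquad(0<r\le1).$$
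*The same holds for the strata of [CHN1].*

So Theorem B is optimal except for the value of $p$, which we do not determine.

**Method.** The starting point is Yu Wang's treatment of stationary connections [Wa]. He detects symmetry through almost cone tips of the monotone quantity, and uses only stationarity and weak-$*$ compactness of energy measures. We apply this idea to the system (1). The main new estimate, Proposition 4, uses a conformal vector field to separate space from time. After that, the Euclidean Reifenberg theorem can be applied to projections and to time slabs.

## 2. Monotonicity and tips

In §§2–5 the flow is defined on $P_5$, $\mu(P_5)\le\Lambda$, and $0<\varepsilon\le\frac14$. The variable of integration is $(z,t)$. The weak forms of (1) are
$$\int \operatorname{div}\xi\,d\mu-D\xi:dA-\xi\cdot db=0,\qquad \int\partial_t\varphi\,d\mu-\nabla\varphi\cdot db-\varphi\,dc=0. \tag{2}$$
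Taking $\varphi=\eta^2$ and using Cauchy–Schwarz for $Q$ gives
$$\int\eta^2dc\le C\int(|\eta\,\partial_t\eta|+|\nabla\eta|^2)\,d\mu.$$
So local bounds on $\mu$ give local bounds on $Q$.

For $t<t_X$ put
$$\tau_X=t_X-t,\qquad \rho_X=(4\pi\tau_X)^{-m/2}e^{-|z-x|^2/4\tau_X},\qquad Z_X=(z-x,-2\tau_X).$$
Let $E_X=A(z-x)-2\tau_Xb$ be the spatial part of $QZ_X$.

Fix $\chi\in C_c^\infty(B_4;[0,1])$ with $\chi=1$ on $B_3$. Fix a smooth $\psi$, positive on $(1,2)$ and zero elsewhere, with $\int\psi=1$. For $X\in\overline P_2$ and $0<r\le1$ define
$$\Theta(X,r)=C_0r+r^{-2}\!\int\chi\rho_X\,\psi(\tau_X/r^2)\,d\mu,\qquad M(X,r)=r^{-2}\!\int\chi\rho_X\,\psi(\tau_X/4r^2)\,dA .$$
Let $\lambda_1(X,r)\le\dots\le\lambda_N(X,r)$ be the eigenvalues of $M(X,r)$. Set $\lambda_i=0$ for $i\le0$ and $\lambda_{N+1}=\infty$.

**Lemma 1.** *For a suitable $C_0=C_0(N,q,\Lambda)$ and $0<r_1<r_2\le1$,*
$$\Theta(X,r_2)-\Theta(X,r_1)\ge r_2-r_1+\int_{2r_1^2\le\tau_X\le r_2^2}\frac{\chi\rho_X}{4\tau_X^2}\,dQ[Z_X]. \tag{3}$$
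*Moreover, $\mu(P_R(X)\cap P_5)\le CR^{m+2}$ for all $X\in\overline P_1$ and $R>0$.*

*Proof.* Combining the identities (2), with $\xi=\nabla\varphi$, gives
$$\int\varphi\,dc+2\nabla\varphi\cdot db+D^2\varphi:dA=\int(\partial_t\varphi+\Delta\varphi)\,d\mu .$$
Take $\varphi=\chi\rho_Xh(\tau_X)$, where $h(\tau)=\int_{\tau/r_2^2}^{\tau/r_1^2}\psi$. Since $(\partial_t+\Delta)\rho_X=-q\rho_X/2\tau_X$ and $\operatorname{tr}A=q\mu$, we get
$$-\int\chi\rho_Xh'\,d\mu=\int\frac{\chi\rho_Xh}{4\tau_X^2}\,dQ[Z_X]+\mathrm{Err}.$$
The left side is the increment of $\Theta-C_0r$. The error terms contain derivatives of $\chi$, so they are supported in $|z-x|\ge1$. As $0\le h\le C\tau^{-1/2}(r_2-r_1)$, Gaussian decay gives $|\mathrm{Err}|\le C(r_2-r_1)$. Also $h=1$ on $[2r_1^2,r_2^2]$. This proves (3).

For $r\le1$ and $X'=(x,t_X+\frac32r^2)$ we have $\mu(P_{r/2}(X))\le Cr^{m+2}\Theta(X',r)\le Cr^{m+2}$. For larger radii the mass bound is trivial. ∎

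Call a flow on $\mathbb R^N\times\mathbb R$ *entire* if $\mu(P_R)\le CR^{m+2}$ for $R\ge1$. For entire flows define $\Theta$ and $M$ with $\chi=1$ and $C_0=0$. The identity above then holds without error.

By Lemma 1, rescalings of any sequence of our flows, at points $X_i\in\overline P_1$ and scales $r_i\to0$, subconverge to an entire flow. The mass bound controls Gaussian tails, so $\Theta$ and $M$ converge along convergent rescaled points and scales.

A point $X$ is a **tip** of an entire flow if $\Theta(X,\cdot)$ is constant. The origin is a tip of every tangent flow.

If $0$ is a tip, then $QZ_0=0$ on $\{t<0\}$, since $Q\ge0$. That is, $Az+2tb=0$ and $z\cdot b+2tc=0$. Hence
$$z\cdot\nabla\mu=\operatorname{div}(Az)-q\mu-z\cdot b=-2t\,\partial_t\mu-q\mu .$$
Thus $X$ is a tip if and only if $\mu$ is self-similar about $X$ on $\{t<t_X\}$.

We need one more identity. Let $X=0$, let $g\in C_c^\infty(0,\infty)$, and let $K$ be a vector field polynomial in $z$ and $\tau$. Putting $\xi=g(\tau)\rho K$ in (2) gives, for every entire flow,
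$$\int g\rho\Big[\Big(\operatorname{div}K-\frac{K\cdot z}{2\tau}\Big)d\mu-DK:dA+\frac{K\cdot dE_0}{2\tau}\Big]=0. \tag{4}$$

**Lemma 2.** *Let $X$ be a tip, and let $V$ be the space of spatial translations preserving $\mu$ on $\{t<t_X\}$.*

(a) *$M(X,r)$ is independent of $r$, and its kernel is $V$.*

(b) *If $Y$ is a tip with $t_Y\le t_X$, then $y-x\in V$ and $M(Y,\cdot)=M(X,\cdot)$. If $t_Y<t_X$, then also $c=0$ and $\partial_t\mu=0$ on $\{t<t_X\}$.*

*Proof.* Let $X=0$ and $Y=(v,a)$. If $a=0$, subtracting $QZ_Y=0$ from $QZ_0=0$ gives $Q(v,0)=0$ on $\{t<0\}$.

If $a<0$, self-similarity shows that every $(sv,s^2a)$ with $s>0$ is a tip. So $Q(v,2sa)=0$ on $\{t<s^2a\}$. Using two arbitrarily small values of $s$ gives $Q(v,0)=Q(0,1)=0$ on $\{t<0\}$.

By (1), $Q(v,0)=0$ implies $\partial_v\mu=0$, and $Q(0,1)=0$ implies $\partial_t\mu=0$.

At a tip, (4) with $K=z_ie_j$ reads
$$\int g\rho\,dA_{ij}=\int g\rho\,(\delta_{ij}-z_iz_j/2\tau)\,d\mu.$$
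So $M$ at a tip is determined by $\mu$. The invariances of $\mu$ now give $M(Y,r')=M(X,r)$ for all $r,r'$.

If $v\in\ker M$, then $Q[(v,0)]=0$ on $\{t<0\}$, so $v\in V$. If $v\in V$, then $(v,0)$ is a tip, so $Av=0$ on $\{t<0\}$. ∎

**Definitions.** Let $X\in\overline P_1$ and $0\le r\le R$.

* $X$ is *$\delta$-pinched on $[r,R]$* if $R\le\delta$ and $\Theta(X,R/\delta)-\Theta(X,\delta r)<\delta$. Here $\Theta(X,0)=\lim_{s\downarrow0}\Theta(X,s)$. "At scale $s$" means on $[s,s]$.
* $X$ is *$(k+1,\varepsilon)$-symmetric at scale $s>0$* if it is $\varepsilon$-pinched at scale $s$ and either
$$\lambda_{k+1}(X,s)<\varepsilon,\qquad\text{or}\qquad \lambda_{k-1}(X,s)<\varepsilon\ \text{ and }\ c(\overline P_{s/\varepsilon}(X))<\varepsilon s^m .$$
* $S^k_{\varepsilon,r}$ is the compact set of $X\in\overline P_1$ that are not $(k+1,\varepsilon)$-symmetric at any scale $s\ge r$.

**Lemma 3.** *We have $S^k\cap\overline P_1\subset\bigcup_iS^k_{1/i}$. For integral Brakke flows and $\eta>0$, there is $\varepsilon=\varepsilon(\eta,N,\Lambda)$ such that $\mathcal S^k_{\eta,r}\cap\overline P_1\subset S^k_{\varepsilon,r}$ for all $r$.*

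*Proof.* Suppose that, in a sequence of flows, $X_i$ is $(k+1,1/i)$-symmetric at scale $s_i$. Then $s_i\to0$, and the rescalings subconverge to a flow with a tip at $0$. By Lemma 2, either its spine has dimension at least $k+1$, or its spine has dimension at least $k-1$ and $c\equiv0$. In both cases $D\ge k+1$. This proves the first claim.

By definition, $\mathcal S^k_{\eta,r}$ consists of the points whose rescalings at all scales in $[r,1]$ are $\eta$-far from every backward self-similar Brakke flow with $D\ge k+1$. The distance used tends to zero under convergence of Brakke flows in $P_1$. So the second claim follows from the same argument and the compactness theorem for integral Brakke flows [I]. ∎

## 3. Two-point estimates

Put $W(X,r)=\Theta(X,4r)-\Theta(X,r)$.

**Proposition 4.** *If $X,Y\in\overline P_1$ and $d(X,Y)\le r\le\frac14$, then*
$$|M(X,r)(y-x)|^2\le C(N,q,\Lambda)\,r^2\big(W(X,r)+W(Y,r)\big).$$

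*Proof.* Rescale at $X$ by the scale $r$, so that $X=0$ and $Y=(v,a)$ with $|v|,|a|\le1$. Write $\tau=\tau_X$ and $\varphi=\chi\rho_X\psi(\tau/4)$, with the rescaled cutoff $\chi$. Since $E_X-E_Y=Av+2ab$,
$$Mv=\int\varphi\,dE_X-\int\varphi\,dE_Y-2a\int\varphi\,db. \tag{5}$$

On the support of $\varphi$ we have $\tau\in[4,8]$, $\tau_Y\in[3,9]$ and $\tau_Y\ge\frac34\tau$. So $\rho_X^2/\rho_{Y'}\le Ce^{-|z|^2/C}$ for $Y'\in\{X,Y\}$. For any fixed vector field $K$ of polynomial growth, Cauchy–Schwarz for $Q$ and Lemma 1 give
$$\Big|\int\varphi K\cdot dE_{Y'}\Big|^2\le C\int_{4\le\tau\le8}\frac{\chi\rho_X^2}{\rho_{Y'}}|K|^2d\mu\int_{4\le\tau\le8}\chi\rho_{Y'}\,dQ[Z_{Y'}]\le C\,W(Y',r). \tag{6}$$
This bounds the first two terms in (5).

For the last term, fix a unit vector $e$ and take the conformal field
$$K=(e\cdot z)z+\big(2(m-1)\tau-|z|^2\big)e .$$
Direct computation gives
$$\operatorname{div}K=(N-1)\,e\cdot z,\qquad \frac{K\cdot z}{2\tau}=(m-1)\,e\cdot z,\qquad DK:A=q\,(e\cdot z)\mu-e\cdot Az .$$
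Since $N-m=q$, the terms containing $\mu$ cancel in (4). The bracket there becomes
$$e\cdot Az+\frac{K\cdot E_X}{2\tau}=2\tau\,e\cdot b+\Big(e+\frac K{2\tau}\Big)\cdot E_X .$$
Testing (2) with $\xi=\varphi K/2\tau$ therefore yields
$$\int\varphi\,e\cdot db=-\int\frac{\varphi}{2\tau}\Big(e+\frac K{2\tau}\Big)\cdot dE_X+O(r).$$
The error comes from $\nabla\chi$, which is supported in $|z|\ge1/r$. By (6) and $W(X,r)\ge3r$, the right side is at most $CW(X,r)^{1/2}$ in absolute value. ∎

Suppose $\lambda_{j+1}(X,s)\ge\varepsilon/4$, and let $V$ be spanned by the first $j$ eigenvectors of $M(X,s)$. Proposition 4 gives, with $C_1=C_1(N,q,\Lambda,\varepsilon)$,
$$\operatorname{dist}(y-x,V)^2\le C_1s^2\big(W(X,s)+W(Y,s)\big)\quad\text{whenever } d(X,Y)\le s. \tag{7}$$

**Lemma 5.** *For each $\zeta>0$ there is $\delta=\delta(\zeta,N,q,\Lambda,\varepsilon)>0$ with the following property. Let $X,Y$ be $\delta$-pinched at scale $s$, with $d(X,Y)\le s$. Then:*

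(a) *$\|M(X,s)-M(X,s/2)\|<\varepsilon/4$ in operator norm.*

(b) *If $X,Y\in S^k_{\varepsilon,\delta s}$ and $\lambda_{k-1}(X,s)\le\varepsilon/2$, then $|t_X-t_Y|\le\zeta^2s^2$.*

*Proof.* Take counterexamples with $\delta_i\to0$ and rescale at $X_i$ by $s_i$. In the limit, $X$ and $Y$ are tips. Part (a) follows from Lemma 2(a).

If (b) fails, the two tips have different times. Let $Y'$ be the earlier one. By Lemma 2, $\lambda_{k-1}(Y',\cdot)\le\varepsilon/2$ and $c=0$ near $Y'$. Choose $a>0$ with $c(\overline P_{2a/\varepsilon}(Y'))=0$. For large $i$, the point converging to $Y'$ is $(k+1,\varepsilon)$-symmetric at scale $as_i\ge\delta_is_i$. This is a contradiction. ∎

## 4. Packing

For a measure $\nu$ on $\mathbb R^N$ let
$$\beta^2(y,s)=\inf_Ls^{-j-2}\int_{B_s(y)}\operatorname{dist}(\cdot,L)^2d\nu,$$
where $L$ runs over affine $j$-planes. We use two Euclidean theorems.

* **Discrete Reifenberg** [NV1]. There is $\delta_0(N)>0$ with the following property. Let $\nu=\sum r_i^j\delta_{x_i}$, where the balls $B_{r_i}(x_i)$ are disjoint and lie in a ball of radius $R$. If
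$$\int_{B_\rho(z)}\int_0^\rho\beta^2(y,s)\frac{ds}s\,d\nu(y)\le\delta_0\rho^j$$
for all balls $B_\rho(z)$, then $\sum r_i^j\le C(N)R^j$.
* **Azzam–Tolsa** [AT]. If $\nu=\mathcal H^j|_E$ is finite and $\int_0^1\beta^2(y,s)\frac{ds}s<\infty$ for $\nu$-a.e. $y$, then $E$ is $j$-rectifiable.

A *dyadic* number means an integer power of $2$.

**Lemma 6.** *There is $\delta_1(N)>0$ with the following property. Let $E\subset\mathbb R^N$ have diameter at most a dyadic $R$. Suppose each $x\in E$ has a radius $r_x\in[0,R]$ and, for each dyadic $s\in[r_x,R]$, a number $w_s(x)\ge0$ and a $j$-dimensional subspace $V_{x,s}$. Assume $\sum_sw_s(x)\le\delta_1$ and*
$$\operatorname{dist}(y-x,V_{x,s})^2\le s^2\big(w_s(x)+w_s(y)\big)\quad\text{whenever } y\in E,\ \max(|x-y|,r_y)\le s .$$

(i) *If $E$ is finite, all $r_x>0$, and $|x-y|\ge\max(r_x,r_y)$ for $x\ne y$, then $\sum r_x^j\le C(N)R^j$.*

(ii) *If $E$ is compact, all $r_x=0$, and the $w_s$ are Borel, then $\mathcal H^j(E)<\infty$ and $E$ is $j$-rectifiable.*

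*Proof.* If $j=0$ and $\delta_1<1/8$, then $E$ has at most one point. If $j=N$, compare volumes. So let $0<j<N$.

Call a ball *nontrivial* if it contains two points of $E$. Let $\hat s$ be the minimum of $R$ and the least dyadic number $\ge2s$. All points of $E$ in a nontrivial ball $B_s(y)$ have $r_x\le\hat s$. Set $w_s=0$ where it is undefined.

Let $\nu$ be a finite measure on $E$. In a nontrivial ball choose $x$ at which $w_{\hat s}$ is at most its $\nu$-average, and use the plane $x+V_{x,\hat s}$. This gives
$$\beta^2(y,s)\le2(\hat s/s)^2s^{-j}\int_{B_s(y)}w_{\hat s}\,d\nu .$$
On other balls $\beta=0$. Suppose $\nu(B_s)\le\Gamma s^j$ for all nontrivial balls. Fubini's theorem and the bound $\int_0^\infty(\hat s/s)^2w_{\hat s}\frac{ds}s\le C\delta_1$ then give
$$\int_{B_\rho(z)}\int_0^\rho\beta^2(y,s)\frac{ds}s\,d\nu(y)\le C(N)\,\Gamma^2\delta_1\rho^j. \tag{8}$$

For (i), let $\nu=\sum r_x^j\delta_x$. We prove $\nu(E)\le C_2R^j$ by induction on $\#E$. Here $C_2(N)\ge1$ is the constant supplied by discrete Reifenberg for the disjoint balls $B_{r_x/2}(x)$.

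The part of $E$ in a nontrivial ball $B_s$ satisfies the hypotheses with $\hat s$ in place of $R$. Remove one point and apply the induction hypothesis. This gives $\nu(B_s)\le(C_2+1)(4s)^j$. So (8) holds with $\Gamma=4^j(C_2+1)$. If $\delta_1$ is small, discrete Reifenberg closes the induction.

For (ii), apply (i) to $r$-separated subsets and let $r\to0$. This gives $\mathcal H^j(E\cap B_s)\le Cs^j$. Now use (8) and Azzam–Tolsa. ∎

**Choice of constants.** Let $\zeta=\zeta(N)\le\frac14$ be the dyadic number chosen in Lemma 8 below. Then fix a dyadic $\delta\le\varepsilon$ such that Lemma 5 holds and $2C_1\delta\le\min(\delta_1,\zeta^2)$.

Let $R$ be dyadic, and let $r\le R$ be dyadic or zero. Call $F$ **$(r,R)$-admissible** if $\operatorname{diam}F\le R$, $F\subset S^k_{\varepsilon,\delta r}$, and every point of $F$ is $\delta$-pinched on $[r,R]$. For $X\in F$, with $s$ ranging over the dyadic numbers in $[r,R]$, we have
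$$\lambda_{k+1}(X,s)\ge\varepsilon,\qquad W(X,s)\le\delta,\qquad\sum_sC_1W(X,s)\le\delta_1. \tag{9}$$

On a range of dyadic scales, call $X$ *horizontal* if $\lambda_{k-1}(X,s)\le\varepsilon/2$ throughout, and *vertical* if $\lambda_{k-1}(X,s)\ge\varepsilon/4$ throughout. A scale at which both inequalities hold is *transitional*. Vertical points occur only when $k\ge2$.

**Lemma 7.** *Let $F$ be finite and $(r,R)$-admissible. Let $r_X\in[r,R]$ be dyadic radii with $d(X,Y)\ge\max(r_X,r_Y)$ for $X\ne Y$. If each $X$ is horizontal or vertical on $[r_X,R]$, then $\sum r_X^k\le C(N)R^k$.*

*Proof.* Let $X\ne Y$ be horizontal, and choose a dyadic $s$ with $s/2<d(X,Y)\le s$. Lemma 5(b) gives $|t_X-t_Y|<d(X,Y)^2$, so $d(X,Y)=|x-y|$. By (7) and (9), Lemma 6(i) applies to the spatial projection of the horizontal points, with $j=k$ and $w_s=C_1W(\cdot,s)$.

For $t\in\mathbb R$, let $F_t$ be the set of vertical points with $|t_X-t|<r_X^2/2$. Distinct points of $F_t$ have $|t_X-t_Y|<\max(r_X,r_Y)^2$, so again $d(X,Y)=|x-y|$. Lemma 6(i) with $j=k-2$ gives $\sum_{F_t}r_X^{k-2}\le CR^{k-2}$. The set $F_t$ is empty outside an interval of length $2R^2$. Integrating in $t$ finishes the proof. ∎

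For an admissible $F$, let $F_0$ be the set of its points with no transitional dyadic scale in $(r,R]$. The next lemma uses the loss of two dimensions at a change of type. This observation also appears in [K].

**Lemma 8.** *Let $F$ be $(r,R)$-admissible. Then $F\setminus F_0$ is covered by countably many sets of diameter at most $R_i$, where the $R_i\in[\zeta r,\zeta R]$ are dyadic and $\sum R_i^k\le\frac12R^k$.*

*Proof.* For $X\in F\setminus F_0$, let $r_X$ be its largest transitional dyadic scale in $(r,R]$. By Lemma 5(a), $X$ is horizontal or vertical on $[r_X,R]$.

In order of decreasing radius, select a maximal family with $d(X,Y)\ge\max(r_X,r_Y)$. The selected balls $P_{r_X}(X)$ cover $F\setminus F_0$. Lemma 7 gives $\sum r_X^k\le C(N)R^k$.

Let $X$ be selected, $s=r_X$, and $Y\in F\cap P_s(X)$. By (7) with $j=k-2$, the point $y$ lies within $\zeta s$ of a fixed $(k-2)$-plane. By Lemma 5(b), $|t_Y-t_X|\le\zeta^2s^2$. So $F\cap P_s(X)$ is covered by $C(N)\zeta^{2-k}$ sets of diameter at most $\zeta s$.

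In total, $\sum R_i^k\le C(N)\zeta^2R^k$. Choose $\zeta$ with $C(N)\zeta^2\le\frac12$. ∎

**Proposition 9.**

(i) *For $r>0$, an $r$-separated $(r,R)$-admissible set has at most $C_*(N)(R/r)^k$ points.*

(ii) *A $(0,R)$-admissible set has finite $\mathcal P^k$ measure. Its points with arbitrarily small transitional dyadic scales form a $\mathcal P^k$-null set.*

*Proof.* (i) By Lemma 5(a), each point of $F_0$ is horizontal or vertical on $[r,R]$. So $\#F_0\le C(R/r)^k$ by Lemma 7.

Put $C_*=\max(2C,\zeta^{-k})$ and induct on $R/r$. Each piece from Lemma 8 contains at most $C_*(R_i/r)^k$ points of $F$. If $R_i\ge r$, this is the induction hypothesis. Otherwise the piece contains at most one point, and $R_i\ge\zeta r$. Summing proves (i).

(ii) Finiteness follows from (i). Every subset $G$ of the exceptional set has $G_0=\emptyset$. So $n$ iterations of Lemma 8 cover the exceptional set with $\sum R_i^k\le2^{-n}R^k$. ∎

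## 5. Proofs of Theorems A and B

### Theorem B

We use the energy decomposition of [CHN1]. Let $L$ be the largest integer with $2^{-L}\ge r$. To $X\in S^k_{\varepsilon,r}$ attach the sequence
$$n_l=\lfloor\Theta(X,2^{-l})/\delta\rfloor,\qquad 0\le l\le L.$$
It is nonincreasing with values in $\{0,\dots,p\}$, where $p=p(N,q,\Lambda,\varepsilon)$. There are at most $(L+2)^p$ such sequences.

Let $F$ be the set of points with a given sequence. Split $\{0,\dots,L\}$ into at most $p+1$ intervals $[l,l']$ on which that sequence is constant.

For each such interval, any subset of $F$ of diameter at most $2^{-l}$ is covered by $C2^{k(l'-l)}$ sets of diameter at most $2^{-l'-1}$. This is trivial if $2^{l'-l}<\delta^{-2}$. Otherwise it follows from Proposition 9(i), because subsets of $F$ of diameter at most $\delta2^{-l}$ are $(2^{-l'}/\delta,\ \delta2^{-l})$-admissible.

Multiplying over the intervals, $F$ is covered by $Cr^{-k}$ sets of diameter at most $r$. Summing over the sequences proves the theorem. ∎

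### Theorem A

The statement is local. By rescaling and Lemma 3, it suffices to consider $S^k\cap S^k_\varepsilon$.

**Step 1: reduction.** The set $S^k_\varepsilon$ is a countable union of Borel $(0,R)$-admissible sets, with varying $R$. By Proposition 9(ii) and Lemma 5(a), almost every point is horizontal at all small scales or vertical at all small scales. By Egorov's theorem and inner regularity, it suffices to treat a compact $(0,R)$-admissible set $F$ such that:

* either all its points are horizontal on $(0,R]$, or all are vertical on $(0,R]$;
* $\Theta(\cdot,s)\to\Theta(\cdot,0)$ uniformly on $F$ as $s\to0$.

Put $j=k$ in the horizontal case and $j=k-2$ in the vertical case. Then $\lambda_{j+1}\ge\varepsilon/4$ at all small dyadic scales. By Lemma 2(a), every tangent flow at a point of $F$ has spine of dimension at most $j$.

Uniform convergence and Lemma 2(b) give the following fact.

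$(*)$ *If the rescalings at $X\in F$ by $s_i\to0$ converge, then every limit of rescaled points of $F$ is a tip of the tangent flow. Its spatial part lies in the spine.*

**Step 2: uniqueness of the spine.** Call $X\in F$ *good* if all its tangent flows have the same $j$-dimensional spine $V_X$. Equivalently, $\lambda_j(X,2^{-l})\to0$ and the span of the first $j$ eigenvectors converges. So the good set is Borel. If $j=0$, every point is good. Assume $j\ge1$.

In the horizontal case let $E$ be the spatial projection of $F$. This projection is an isometry, as in Lemma 7. In the vertical case let $E$ be any time slice of $F$. By Lemma 6(ii), $E$ is $j$-rectifiable with finite measure.

At $\mathcal H^j$-a.e. $x\in E$ there is therefore an approximate tangent plane $V$. For any $s_i\to0$, each vector of $V$ is a limit of points of $(E-x)/s_i$. By $(*)$, every spine at the corresponding point $X$ contains $V$, and hence equals $V$. So $X$ is good. This settles the horizontal case.

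In the vertical case, let $B$ be a compact set of points of $F$ that are not good. Every time slice $B_t$ is $\mathcal H^j$-null. For dyadic $r$, let $\mathcal N_r$ be a maximal $r$-separated subset of $B$, and put
$$n_r(t)=\#\{X\in\mathcal N_r:|t_X-t|<r^2/2\}.$$
As in Lemma 7, at most $C(\rho/r)^j$ of the counted points project into any given ball of radius $\rho\ge r$. In particular $r^jn_r(t)\le CR^j$.

Fix $t$, and cover $B_t$ by finitely many open balls with $\sum\rho_i^j$ arbitrarily small. By compactness, all counted points project into these balls when $r$ is small. Hence $r^jn_r(t)\to0$. Dominated convergence gives
$$r^k\,\#\mathcal N_r=\int r^jn_r(t)\,dt\to0 .$$
So $\mathcal P^k(B)=0$. Thus almost every point of $F$ is good in both cases.

**Step 3: graphs.** Let $X$ be good and let $Y\to X$ in $F$. By $(*)$,
$$\operatorname{dist}(y-x,V_X)=o(d(X,Y)).$$
In the horizontal case we also have $|t_Y-t_X|=o(d(X,Y)^2)$. Indeed, by uniform convergence, Lemma 5(b) applies at small scales with arbitrarily small $\zeta$.

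Given $L>0$, split the good points into countably many sets of small diameter, on each of which these errors are uniformly small and $V_X$ is close to a fixed plane. Each such set is an $L$-graph. This proves rectifiability.

**Step 4: $D=k$.** In the horizontal case, a good point of $S^k$ has $k=\dim V_X\le D\le k$.

In the vertical case, let $G\subset F$ be the closure of one of the graphs, and let $\Pi:G\to V\times\mathbb R$ be its projection, which is bi-Lipschitz for $d$. For almost every $X\in G$, the point $\Pi X$ is a Lebesgue density point of $\Pi G$ with respect to parabolic balls. By $(*)$, every tangent flow at such an $X$ has a tip at every positive time. By Lemma 2(b) it is static. If $X$ is also good, then $D=j+2=k$. ∎

## 6. Proof of Theorem C

Two crossing planes stay static until $t=0$. Then their intersection line is resolved in a way that alternates at each dyadic scale. This forces singularities at distance about $2^{-j}$ from the origin, at times about $4^{-j}$. Adding three static planes removes their remaining symmetries.

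We use the compactness theorem for integral Brakke flows [I], monotonicity, upper semicontinuity of Gaussian density, and the following three results.

* **Local regularity** [W2]. There is $\varepsilon_0>0$ such that, if smooth flows converge to a Brakke flow with Gaussian density less than $1+\varepsilon_0$ at a point, then the convergence is smooth near that point.
* **Parity** [W3]. Limits of smooth flows have no mod $2$ boundary. In particular, they have no junctions of an odd number of sheets, counted with multiplicity.
* **Barriers** [HW]. The support of an integral Brakke flow cannot first meet a moving region at an interior point. Nor can it do so at a smooth boundary point where the outward velocity is less than $H\cdot\nu$, with $\nu$ the outward normal. In $\mathbb R^3$, if the support misses $B_R(p)$ at time $0$, it misses $B_{\sqrt{R^2-4t}}(p)$ at time $t$.

In this section $(x,y,z)$ are coordinates on $\mathbb R^3$, and "the axis" is the $z$-axis. Put $\alpha=1/20$ and $\mathbf C=\{|y|=\alpha|x|\}$.

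### Step 1: approximating flows

For small $\sigma>0$ let $J_\sigma=\{0\}\cup\{2^{-j}:j\ge1,\ 2^{-j}\ge\sigma\}$, and let
$$f=\min\Big\{\alpha|x|-|y|+\sigma^2,\ \ \sqrt{x^2+\operatorname{dist}(z,J_\sigma)^2}-\sigma\Big\}.$$
For $\lambda=2^n$, let $u_\lambda$ be the entire graphical mean curvature flow in $\mathbb R^4$ with Lipschitz initial value $\lambda f$ [EH]. It is smooth for $t>0$.

The function $f$ is even in $x$ and $y$, nondecreasing in $|x|$, and nonincreasing in $|y|$. By the maximum principle, so is $u_\lambda$. Hence the unit normal of the graph satisfies
$$xy\,\nu_x\nu_y\le0. \tag{10}$$

Consider the graphs of $u_\lambda-\lambda\gamma$. For almost every $\gamma$, two things hold as $n\to\infty$.

(a) The initial area measures converge to $\mathcal H^2|_{\{f=\gamma\}}\times\mathcal L^1$. This follows from the coarea formula and Lebesgue differentiation, since $|\nabla f|\ge1$ a.e.

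(b) The integral of $\nu_4^2$ over the graphs, in any compact spacetime region, tends to $0$. Indeed, it is bounded by $|K\cap\{|u_\lambda-\lambda\gamma|\le R\}|$ for some compact $K\subset\mathbb R^3\times[0,\infty)$ and some $R$. The integral of this quantity in $\gamma$ is $2R|K|/\lambda$, which is summable in $n$.

Fix such a $\gamma$ with $|\gamma|<\sigma^2/2$, and pass to a subsequential limit. By (b) and (1), the limit is invariant in the fourth direction. So it is the product of a line with an integral Brakke flow $\mu^\sigma$ in $\mathbb R^3$ starting from $\{f=\gamma\}$.

The set $\{f=\gamma\}$ misses the balls $B_{\sigma/2}(0,0,z_0)$ for $z_0\in J_\sigma$. It also misses
$$U_1=\{|y|>\alpha|x|+2\sigma^2\},\qquad U_2=\{|y|<\alpha|x|+\sigma^2/2,\ \operatorname{dist}(z,J_\sigma)>2\sigma\}.$$

### Step 2: the holes grow

We claim that, for $z_0\in J_\sigma$ and all $t>0$, the support of $\mu^\sigma$ at time $t$ misses
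$$\Omega_t=\Big\{|y|\le\tfrac14\sqrt t,\ \ \sqrt{x^2+(z-z_0)^2}\le a(y,t)\Big\},\qquad a=\sqrt t+\frac{4y^2}{\sqrt t}.$$

For $\sqrt t\le30\sigma^2$, this follows by shrinking the ball $B_{\sigma/2}(0,0,z_0)$.

For $\sqrt t\ge30\sigma^2$, the balls of radius $20\sqrt t$ centred at $(0,\pm20.1\sqrt t,z_0)$ lie in $U_1$. At time $t$ they have shrunk to radius $\sqrt{396\,t}$. They still contain the flat faces of $\Omega_t$, because $19.85^2+1.25^2<396$.

On the lateral boundary we have $|a_y|\le2$, so
$$a_t\le\frac1{2\sqrt t}<\frac{8}{5\sqrt t}-\frac1{\sqrt t}\le\frac{a_{yy}}{1+a_y^2}-\frac1a .$$
This is the strict barrier inequality, and the claim follows.

### Step 3: the bridges between holes persist

Let $\ell=2^{-j-1}$ with $j\ge1$, let $z_*=\frac32\ell$, and let $\sigma<\ell/8$. We claim that the support misses $(0,0,z_*)$ for $0\le t\le\kappa\ell^2$, where $\kappa\in(0,1)$ is an absolute constant. Put
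$$h(\xi)=\frac\alpha4\Big(e^{-\xi^2}+2\xi\int_0^\xi e^{-s^2}ds\Big).$$
Then $h>0$, $|h'|<\alpha/2$, and
$$\tfrac12(h-\xi h')=\tfrac14h''<\frac{h''}{1+h'^2}. \tag{11}$$
Choose $L$ with $\alpha L-h(L)>4$. Choose a smooth $g$ with $g=0$ on $(-\infty,0]$, $g'>0$ on $(0,\infty)$, and $g(1)=1$. For a constant $K\ge3$ and $\sqrt t<\ell/(8K)$, define
$$\xi=\frac x{\sqrt t},\qquad\eta=\frac y{\sqrt t},\qquad\omega=K+\frac{|z-z_*|-\ell/8}{\sqrt t},$$
$$\Omega'_t=\Big\{|\xi|\le L,\ \ \frac{\eta^2}{h(\xi)^2}+g(\omega)\le1\Big\}.$$

The lateral boundary of $\Omega'_t$ is smooth. On it,
$$\sqrt t\,(\text{outward velocity}-H\cdot\nu)=G(\xi,\eta,\omega)-\tfrac K2|\nu_z|,$$
where $G$ and $|\nu_z|$ are continuous functions of $(\xi,\eta,\omega)$ that do not depend on $K,t,\ell$.

By (11), $G<0$ where $\omega\le0$. So $\{G\ge0\}$ is a compact subset of $\{\omega>0\}$, and there $\nu_z\ne0$. Hence the strict barrier inequality holds for a large absolute $K$.

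The ball of radius $3\sqrt t$ about any point of the faces $|\xi|=L$ lies in $U_2$. So the support misses these faces at time $t$. For very small $t$, the set $\Omega'_t$ lies in a fixed compact subset of $U_2$, so the support misses it. The barrier principle proves the claim, with $\kappa=(9K)^{-2}$.

### Step 4: a singularity at each scale

Let $v_\lambda(z,t)=u_\lambda(0,0,z,t)-\lambda\gamma$. Zeros of $v_\lambda$ can accumulate only on the support of $\mu^\sigma$ or, at $t=0$, on $\{f=\gamma\}$. Steps 2 and 3, together with the signs at $t=0$, therefore give the following for large $\lambda$:

* $v_\lambda<0$ on $\{\ell,2\ell\}\times[0,\ell^2]$ and on $[\ell,2\ell]\times\{\ell^2\}$;
* $v_\lambda(z_*,\kappa\ell^2)>0$.

So at some time in $[\kappa\ell^2,\ell^2]$, the maximum of $v_\lambda$ over $[\ell,2\ell]$ is zero and is attained in the interior. By evenness, $\nabla u_\lambda=0$ there, so $|\nu_4|=1$.

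By (b), the convergence cannot be smooth near a limit of these points. Hence $\mu^\sigma$ has Gaussian density at least $1+\varepsilon_0$ at some point of
$$\mathcal R_j=\{(0,0)\}\times[\ell,2\ell]\times[\kappa\ell^2,\ell^2].$$

Now let $\sigma\to0$ along a subsequence. The walls of the initial holes have total area $O(\sigma^2\log(1/\sigma))$. So the limit flow $\mu$ satisfies $\mu_0\le\mathcal H^2|_{\mathbf C}$. Extend it by $\mu_t=\mathcal H^2|_{\mathbf C}$ for $t<0$. The result is an eternal integral Brakke flow with three properties:

* all its Gaussian density ratios are at most $2$;
* $\mu_t(B_{\sqrt t/4}(0))=0$ for $t>0$, by Step 2;
* it has density at least $1+\varepsilon_0$ at a point $X_j\in\mathcal R_j$, for every $j\ge1$.

Let $\tilde\mu$ be the sum of $\mu$ and the three static coordinate planes. Its entropy is at most $5$.

### Step 5: no symmetry at any scale

**Claim.** *No sequence of rescalings of $\tilde\mu$, at points $X_{j_i}$ and scales $s_i>0$, converges to a flow with a tip at $0$ and $D\ge1$.*

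*Proof.* Suppose such a sequence exists. Pass to a subsequence along which all four summands converge. Let $\mu_\infty$ be the limit coming from $\mu$, and let $\ell_i=2^{-j_i-1}$.

By monotonicity, a tip of the sum is a tip of each summand. By Lemma 2, the spine of the sum lies in the spine of each summand, and if the sum is static then so is each summand. The planes $x=0$ and $y=0$ survive in the limit, so the spine lies in the axis. Thus $\mu_\infty$ is static, or it is invariant along the axis for $t<0$.

*Case 1: $\ell_i/s_i$ is bounded.* The plane $z=0$ also survives. So the spine is trivial and $\mu_\infty$ is static. But $\mu_\infty$ equals $\mathbf C$ at early times, and has a hole on the axis at later times. This is a contradiction.

*Case 2: $s_i/\ell_i\to0$ along a subsequence.* Let $\theta\in[1+\varepsilon_0,2]$ be the Gaussian density of $\mu_\infty$ at $0$.

Suppose $\theta=2$. By monotonicity, the rescalings of $\mu$ at $X_{j_i}$ by $\ell_i$ subconverge to a flow with a tip at $0$. This flow equals $\mathbf C$ for $t<-1$, and hence for all $t<0$. That contradicts its hole at time $-\kappa/2$. So $\theta<2$. By monotonicity, all densities of $\mu_\infty$ are less than $2$.

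The time $-1$ slice of $\mu_\infty$ has one of two forms. It is the cone over a stationary integral $1$-varifold in the unit sphere, or the product of the axis with a stationary integral $1$-varifold in the plane with the Gaussian metric. Such $1$-varifolds are geodesic networks [AA]. Parity and density less than $2$ exclude junctions and higher multiplicity.

In the first form, the network is therefore a single great circle. In the second, it is a single line through $0$ or the circle of radius $\sqrt2$, because these are the only embedded shrinking curves [AL] and any two of them meet.

Since $\theta>1$, the slice is the multiplicity-one cylinder about the axis. A diagonal sequence of rescaled graphs from Step 1 converges to $\mu_\infty\times\mathbb R$. By local regularity, the convergence is smooth near $t=-1$.

The rescalings are centred on the axis, so they preserve (10). But on the cylinder $xy\,\nu_x\nu_y=x^2y^2/2$, which is somewhere positive. This is a contradiction. ∎

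### Conclusion

By the Claim and the proof of Lemma 3, all the $X_j$ lie in $S^0_\varepsilon(\tilde\mu)$ for a single $\varepsilon>0$.

They also lie in $\bigcap_r\mathcal S^0_{\eta,r}$ for a single $\eta>0$. Otherwise some limit of rescalings at the $X_j$ would agree in $P_1$ with a backward self-similar flow having $D\ge1$. Rescaling further, slowly enough, would contradict the Claim.

For general $k$, take $\tilde\mu\times\mathbb R^k$. Limits of its rescalings are products with $\mathbb R^k$, and this product raises $D$ by exactly $k$. So the same argument puts all the discs $\{X_j\}\times B^k_{1/2}$ in a single $k$-th quantitative stratum, for either definition.

The $z$-coordinate of $X_j$ lies in $[2^{-j-1},2^{-j}]$. So infinitely many of the discs are disjoint, which gives $\mathcal P^k(S^k_\varepsilon)=\infty$. Also, at least a constant times $\log(2/r)$ of them are $2r$-separated, and the $r$-neighbourhood of each has volume at least a constant times $r^{N+2-k}$. This proves Theorem C. ∎
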